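\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\LL}{\mathcal L}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}

\title[A short proof of the volume Helly theorem]{A short proof of the volume Helly theorem,\\ and the sharp exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Nasz\'odi proved that every family of convex sets in $\R^d$ whose intersection has volume one has a subfamily of at most $2d$ members whose intersection has volume at most $Ce^dd^{2d}$. We prove this, with the bound $e\,d^{2d}$, from two applications of Helly's theorem and the determinant of a triangular matrix. The proof uses no ellipsoids, no polarity and no extremal simplex. A second short argument gives the bound $(15\sqrt d)^d$. This improves the best previous bound $(Cd)^{3d/2}$ and is optimal up to the constant $15$.
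\end{abstract}

\maketitle

\section{Introduction}

Let $v(d)$ be the least constant with the following property: every family $\FF$ of convex sets in $\R^d$ with $\vol(\bigcap\FF)>0$ has a subfamily $\GG$ with $|\GG|\le 2d$ and $\vol(\bigcap\GG)\le v(d)\vol(\bigcap\FF)$. The facet half-spaces of a cube show that $2d$ cannot be lowered.

\subsection*{Known results}
B\'ar\'any, Katchalski and Pach \cite{BKP82,BKP84} proved $v(d)\le d^{2d^2}$ and conjectured $v(d)\le d^{cd}$. Nasz\'odi \cite[Theorem~1.1]{N} confirmed the conjecture by proving
\begin{equation}\label{eq:N}
 v(d)\le Ce^dd^{2d}
\end{equation}
with an absolute constant $C$. His proof uses John's theorem, the Dvoretzky--Rogers lemma, polarity and Carath\'eodory's theorem. Brazitikos \cite{B} refined it to obtain $v(d)\le (Cd)^{3d/2}$. To our knowledge this is still the best upper bound, while the known lower bound has the form $(cd)^{d/2}$; see the recent account in \cite{I}.

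Ivanov and Nasz\'odi \cite{IN} proved the weaker bound $(2d)^{3d}$ without John's theorem. Almendra-Hern\'andez, Ambrus and Kendall \cite{AAK} sharpened their method and recovered the bound of Brazitikos. The simplest earlier route to \eqref{eq:N} that we know is to apply \cite[Theorem~1]{AAK} to the polar of $\bigcap\FF$ about its centroid, as in \cite{IN}. This gives the factor $(d(d+2))^d$.

\subsection*{What is new}
Our main purpose is to give a simpler proof of \eqref{eq:N}. The following statement contains \eqref{eq:N} with $C=1$. The family may be infinite, and its members need not be closed.

\begin{theorem}\label{thm:simple}
Let $\FF$ be a family of convex sets in $\R^d$ with $\vol(\bigcap\FF)>0$. Then some $\GG\subseteq\FF$ with $|\GG|\le2d$ satisfies
\[
 \vol\Bigl(\bigcap\GG\Bigr)\le e\,d^{2d}\,\vol\Bigl(\bigcap\FF\Bigr).
\]
\end{theorem}

Section~\ref{sec:simple} is the entire proof. Apart from basic properties of convex sets, it uses only \emph{Helly's theorem}: if finitely many convex sets in $\R^d$ have no common point, then some $d+1$ or fewer of them have no common point.

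As in \cite{N,B,AAK}, we select $d$ half-spaces that form a cone, and then $d$ more that cut the cone off. In those papers the main work is to choose the first $d$ \emph{well}. In \cite{N,B} they come from John's theorem and the Dvoretzky--Rogers lemma. In \cite{AAK} they come from a simplex of maximal volume in the polar body; maximality places the polar body in a parallelotope, the parallelotope is placed in a second simplex, and the resulting chain of inclusions is dualized. (That argument also gives containment in a homothet, which ours does not.)

The new observation is that, for volume, \emph{no optimization is needed}. Start at a central point and move in any direction until you hit a facet. Repeat from the same point, each time moving parallel to all the facets already hit. The $d$ facets found in this way always work. Their determinant is never estimated, because it cancels.

Our second result determines the growth of $v(d)$. Let $\omega_d$ be the volume of the Euclidean unit ball in $\R^d$.

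\begin{theorem}\label{thm:sharp}
For every $d\ge1$,
\[
 \frac1{\omega_d}\le v(d)\le\frac{30^d}{\omega_d}.
\]
In particular, $(\sqrt d/5)^d\le v(d)\le(15\sqrt d)^d$.
\end{theorem}

The upper bound is the new part. It is proved in Section~\ref{sec:sharp}, which is not needed for Theorem~\ref{thm:simple}.

\section{Proof of Theorem~\ref{thm:simple}}\label{sec:simple}

\subsection{Polytopes}\label{sec:poly}
Let $\LL$ be a finite set of non-constant affine functions on $\R^d$ such that
\[
 P=\{x:\ \ell(x)\ge0\text{ for all }\ell\in\LL\}
\]
is bounded and has non-empty interior. We show that at most $2d$ of these inequalities define a set $Q$ with
\begin{equation}\label{eq:poly}
 \vol Q\le\bigl(d(d+1)\bigr)^d\vol P.
\end{equation}

\smallskip\noindent\textbf{Step 1: a central point.}
This step is classical; see \cite{DGK}. For each $\ell\in\LL$, let $p_\ell$ maximize $\ell$ on $P$, so that $\ell(p_\ell)>0$. Consider the half-spaces $\{x:\ell(x)\ge \ell(p_\ell)/(d+1)\}$. Any $d+1$ or fewer of them contain the average of the corresponding points $p_\ell$, because each $\ell$ is non-negative on $P$. By Helly's theorem they all share a point $o$, which is interior to $P$. Rescale the functions so that $\ell(o)=1$. Then $\ell\le d+1$ on $P$ for every $\ell\in\LL$.

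\smallskip\noindent\textbf{Step 2: the first $d$ inequalities.}
For $k=1,\dots,d$ in turn, let $q_k$ be any boundary point of $P$ with
\[
 \ell_1(q_k)=\dots=\ell_{k-1}(q_k)=1,
\]
and let $\ell_k\in\LL$ be any function that vanishes at $q_k$. The point $q_k$ exists because these $k-1<d$ equations hold on some line through $o$, and $P$ is bounded. The matrix $\bigl(\ell_i(o)-\ell_i(q_k)\bigr)_{i,k=1}^d$ is triangular with ones on the diagonal. Hence the affine map $L=(\ell_1,\dots,\ell_d)$ sends $\conv\{o,q_1,\dots,q_d\}\subseteq P$ onto a simplex of volume $1/d!$. So $L$ is invertible and $\vol L(P)\ge1/d!$.

\smallskip\noindent\textbf{Step 3: the other $d$ inequalities.}
Put $s=d(d+1)$. By Step 1, the set $H=\{\ell_1+\dots+\ell_d>s\}$ and the half-spaces $\{\ell\ge0\}$, $\ell\in\LL$, have no common point. By Helly's theorem, some $d+1$ or fewer of these sets have no common point, and $H$ is among them since $P\neq\emptyset$. Thus at most $d$ of the inequalities $\ell\ge0$ imply $\ell_1+\dots+\ell_d\le s$. Together with $\ell_1\ge0,\dots,\ell_d\ge0$, they define a set $Q$ with
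\[
 L(Q)\subseteq\{y\in\R^d:\ y_1,\dots,y_d\ge0,\ \ y_1+\dots+y_d\le s\}.
\]
Therefore $\vol L(Q)\le s^d/d!\le s^d\vol L(P)$. Since $L$ preserves ratios of volumes, this proves \eqref{eq:poly}.

\subsection{Arbitrary families}\label{sec:general}
It remains to make the standard reduction to polytopes, which \cite{N,AAK} quote from \cite{BKP82,BKP84}. We include it for completeness.

Let $K=\bigcap\FF$. If $\vol K=\infty$, there is nothing to prove. Otherwise $K$ is bounded and has an interior point, which we take as the origin. Fix $t>1$. If $x\in\partial(tK)$, then $x/\sqrt t$ lies outside $K$, and hence outside some $F\in\FF$. Take a closed half-space that contains $F$ and has $x/\sqrt t$ on its boundary. It has the origin in its interior, so it misses $x$.

By compactness of $\partial(tK)$, finitely many such half-spaces have an intersection $P$ that misses $\partial(tK)$. As $P$ is convex and contains $K$, we have $K\subseteq P\subseteq tK$. Apply \eqref{eq:poly} to $P$, and replace each selected half-space by a member of $\FF$ contained in it. This gives $\GG\subseteq\FF$ with $|\GG|\le2d$ and
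\[
 \vol\Bigl(\bigcap\GG\Bigr)\le t^d\Bigl(1+\frac1d\Bigr)^d d^{2d}\vol K .
\]
Since $(1+1/d)^d<e$, a value of $t$ close enough to $1$ proves Theorem~\ref{thm:simple}.\qed

\section{Proof of Theorem~\ref{thm:sharp}}\label{sec:sharp}

We now choose the first $d$ facets at random. We then cut off their cone at the point where the \emph{product} of the distances to them is largest. The product is useful because its expectation is the same at every point of the polytope, and its maximum is at most $4^d$ times its average over the polytope.

Some ingredients are borrowed. The normalization in Step~A is due to Petty \cite{Pe}. The random determinant identity in Step~B appears in \cite{Pi}, and a remark in \cite{N} suggests it as a substitute for the Dvoretzky--Rogers lemma. Facet areas are also used as weights in Ivanov's colorful volume theorem \cite{I}.

For the upper bound we quote the Cauchy--Binet formula and the classical \emph{isoperimetric inequality}: a convex body in $\R^d$ with volume $V$ and surface area $S$ satisfies $S^d\ge d^d\omega_dV^{d-1}$.

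\subsection{The upper bound}
Let $P$ be as in Section~\ref{sec:poly}. Keep one inequality for each facet, and scale it to the form
\[
 \ell_j(x)=\langle u_j,x\rangle+b_j\ge0,\qquad |u_j|=1.
\]
Let $A_j$ be the area of the $j$th facet, $S=\sum_jA_j$ and $V=\vol P$. Cutting $P$ into pyramids with apex $x$ gives
\begin{equation}\label{eq:pyr}
 \sum_jA_j\ell_j(x)=dV\qquad\text{for every }x\in P.
\end{equation}

\smallskip\noindent\textbf{Step A: normalization.}
If $T$ is linear and $\det T=1$, then $TP$ has surface area $\sum_jA_j|Bu_j|$, where $B=(T^{-1})^{\mathsf T}$. This expression is a norm on matrices $B$, because the $u_j$ span $\R^d$. It therefore attains its minimum on the closed set $\{\det B=1\}$. Our problem is affinely invariant, so we may replace $P$ by a minimizing image and assume that the minimum is at $B=I$.

At $I$, the gradient of the norm is $\sum_jA_ju_ju_j^{\mathsf T}$ and the gradient of $\det$ is $I$. By the Lagrange multiplier rule the first is a multiple of the second. Taking traces, we get
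\begin{equation}\label{eq:iso}
 \sum_j\frac{A_j}{S}\,u_ju_j^{\mathsf T}=\frac1d\,I.
\end{equation}

\smallskip\noindent\textbf{Step B: the first $d$ inequalities.}
Choose indices $j_1,\dots,j_d$ independently, each equal to $j$ with probability $A_j/S$. Put
\[
 f(x)=\ell_{j_1}(x)\cdots\ell_{j_d}(x),\qquad D=|\det(u_{j_1},\dots,u_{j_d})|.
\]
By independence, \eqref{eq:pyr} and the isoperimetric inequality,
\[
 \E f(x)=\Bigl(\frac{dV}{S}\Bigr)^d\le\frac V{\omega_d}\qquad\text{for every }x\in P.
\]
The $u_j$ are unit vectors, so $D\le1$. By the Cauchy--Binet formula and \eqref{eq:iso},
\[
 \E D\ge\E D^2=d!\,\det\Bigl(\sum_j\frac{A_j}{S}\,u_ju_j^{\mathsf T}\Bigr)=\frac{d!}{d^d}.
\]
Consequently the inequality
\begin{equation}\label{eq:good}
 \frac1V\int_Pf\ \le\ \frac V{\omega_d}\cdot\frac{d^d}{d!}\,D
\end{equation}
holds in expectation, and so it holds for some outcome. Fix such an outcome. The left side is positive, so $D>0$. In particular the chosen indices are distinct, and we relabel them $1,\dots,d$.

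\smallskip\noindent\textbf{Step C: the other $d$ inequalities.}
Let $z$ maximize $f=\ell_1\cdots\ell_d$ on $P$. Then $\ell_i(z)>0$ for $i\le d$. The set $(z+P)/2\subseteq P$ has volume $2^{-d}V$, and on it $\ell_i\ge\ell_i(z)/2$ for each $i$. Hence
\begin{equation}\label{eq:max}
 f(z)\le\frac{4^d}{V}\int_Pf.
\end{equation}
For $x\in P$, the derivative of $\log f$ at $z$ in the direction $x-z$ is at most $0$. This says that
\[
 \sum_{i=1}^d\frac{\ell_i(x)}{\ell_i(z)}\le d\qquad\text{for every }x\in P.
\]
By Helly's theorem, exactly as in Step~3, at most $d$ of the inequalities defining $P$ imply this one. Let $Q$ be the set defined by these together with $\ell_1\ge0,\dots,\ell_d\ge0$.

The affine map $x\mapsto(\ell_i(x)/\ell_i(z))_{i=1}^d$ multiplies volumes by $D/f(z)$. It sends $Q$ into the simplex $\{y:y_i\ge0,\ \sum_iy_i\le d\}$, which has volume $d^d/d!$. By \eqref{eq:max}, \eqref{eq:good} and $d^d/d!\le e^d$,
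\[
 \vol Q\le\frac{d^d}{d!}\cdot\frac{f(z)}D\le4^d\Bigl(\frac{d^d}{d!}\Bigr)^2\frac V{\omega_d}\le\frac{(4e^2)^d}{\omega_d}\,\vol P.
\]
The reduction in Section~\ref{sec:general}, with $t=30/(4e^2)>1$, now gives $v(d)\le30^d/\omega_d$. The unit ball contains a cube of side $2/\sqrt d$, so $\omega_d\ge(2/\sqrt d)^d$ and $v(d)\le(15\sqrt d)^d$.

\subsection{The lower bound}
A bound of this order is known, and we include a short derivation. Let $\gamma$ be the standard Gaussian measure on $\R^d$. \v Sid\'ak's inequality \cite{S} states that $\gamma(\bigcap_iW_i)\ge\prod_i\gamma(W_i)$ for any finitely many slabs $W_i=\{x:|\langle w_i,x\rangle|\le1\}$.

Let $\FF$ consist of all half-spaces $\{x:\langle w,x\rangle\le1\}$ with $|w|=1$, so that $\vol(\bigcap\FF)=\omega_d$. If $\GG\subseteq\FF$ and $|\GG|\le2d$, then $\bigcap\GG$ contains an intersection of at most $2d$ such slabs, each of Gaussian measure greater than $2/3$. The density of $\gamma$ is at most $(2\pi)^{-d/2}$, so
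\[
 \vol\Bigl(\bigcap\GG\Bigr)\ge(2\pi)^{d/2}(2/3)^{2d}>1.
\]
Thus $v(d)\ge1/\omega_d$. Finally,
\[
 \frac1{\omega_d}=\frac{\Gamma(d/2+1)}{\pi^{d/2}}\ge\Bigl(\frac d{2\pi e}\Bigr)^{d/2}\ge\Bigl(\frac{\sqrt d}5\Bigr)^d,
\]
which completes the proof of Theorem~\ref{thm:sharp}.\qed

\end{document}
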